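\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\cO}{\mathcal O}
\newcommand{\cG}{\mathcal G}
\newcommand{\cM}{\mathcal M}
\newcommand{\be}{\mathbf e}
\newcommand{\bi}{\mathbf i}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\LDE}{\mathrm{LDE}}
\DeclareMathOperator{\mes}{mes}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\spec}{spec}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}{\bf Remark}[section]
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[Quasi-periodic Landau Hamiltonians]{Anderson localization and Hall plateaus for quasi-periodic Landau Hamiltonians}
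\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the plateaus of the integer quantum Hall effect occur for Landau Hamiltonians with quasi-periodic potentials, for a strong field $B$ and most frequencies. For a lattice of dots with analytic quasi-periodic amplitudes, the low Landau bands are Anderson localized outside exponentially small windows around the Landau levels. For analytic quasi-periodic potentials with nondegenerate extrema, the band edges are localized. In both cases the Hall conductance is a constant integer on each localized interval, and these intervals carry a positive density of states.
\end{abstract}

\maketitle

\section{Introduction and main results}

Let $H_B=(-\bi\nabla-\mathbf a)^2$, $\mathbf a=\frac B2(x_2,-x_1)$, be the Landau Hamiltonian on $L^2(\R^2)$. Its spectrum consists of the levels $B_j=(2j-1)B$, $j\ge1$, which a bounded potential $V$ broadens into bands. For which $V$ does the Hall conductance of $H_B+V$ stay at an integer while the electron density varies? A spectral gap is not enough, since it holds no states. A plateau requires an interval of localized states inside a band \cite{Lau81,Hal82,Kun87}. Given suitable decay of the Fermi projection, quantization is known for general ergodic potentials \cite{BES94,ASS94,AG98,GKS09}, and the setting of \cite{GKS09} explicitly includes quasi-periodic ones. In this paper we prove that decay, together with Anderson localization, for quasi-periodic potentials.

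The random case is well developed. Combes-Hislop \cite{CH96} proved localization for alloy-type potentials with independent amplitudes at large $B$, outside windows around the Landau levels that shrink like a power of $B$; see also Wang \cite{Wan97}. Dorlas-Macris-Pul\'e \cite{DMP99} treated random point impurities. Germinet-Klein-Schenker \cite{GKS07} proved constancy of the Hall conductance in the localized region and deduced dynamical delocalization in each band. These proofs of localization use independence and averaging over the amplitudes.

Periodic potentials behave differently. At rational flux the spectrum is generically absolutely continuous \cite{Klo10}. At Diophantine flux, Dinaburg-Sinai-Soshnikov \cite{DSS97} constructed a complete family of generalized eigenfunctions in the low bands for certain anisotropic potentials.

For quasi-periodic lattice operators, the method of large deviations and semi-algebraic sets goes back to Bourgain-Goldstein \cite{BG00}. Localization at large coupling was proved on $\Z^2$ by Bourgain-Goldstein-Schlag \cite{BGS02}, on $\Z^d$ by Bourgain \cite{Bou07}, and for arbitrarily many frequencies by Jitomirskaya-Liu-Shi \cite{JLS20}. See \cite{CSZ26} for a recent development. These results perturb a multiplication operator, whose spectral projections have zero Hall conductance. Quasi-periodic quantum Hall systems have been studied numerically \cite{KVG24,BC26}, and their classical limit leads to Novikov's problem on level lines \cite{DM18}. We know of no earlier proof of localization, or of a plateau, inside a band of a quasi-periodic Landau Hamiltonian.

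Our setting is as follows. Let $\T^b=\R^b/\Z^b$ and let $v:\T^b\to\R$ be real analytic and nonconstant. The phase is $\theta\in\T^b$. The frequency matrix $\Omega$ ranges over a fixed closed cube $\cO\subset\R^{b\times2}$. We consider $H=H_B+V_{\theta,\Omega}$ for two kinds of potentials.

\smallskip\noindent
{\bf Model I.} Here $b\ge1$ and
\begin{equation*}
V_{\theta,\Omega}(x)=\sum_{n\in\Z^2}v(\theta+\Omega n)\,u(x-n),
\end{equation*}
where $u\ge0$ is a nonzero bounded measurable function with compact support in $(-\frac12,\frac12)^2$.

\smallskip\noindent
{\bf Model II.} Here $b\ge3$, all matrices in $\cO$ have rank two, and
\begin{equation*}
V_{\theta,\Omega}(x)=v(\theta+\Omega x).
\end{equation*}
We assume that the Hessian of $v$ is nondegenerate wherever $v$ attains its minimum $v_-$ or its maximum $v_+$.

\smallskip
Let $\chi_n$ be the indicator of $n+[-\frac12,\frac12)^2$, let $P_E=\mathbf 1_{(-\infty,E]}(H)$, and let $\E$ denote integration over $\theta$. As in \cite{GKS09}, the Hall conductance is
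\begin{equation}\label{hall}
\sigma(E)=-2\pi\bi\,\E\tr\big(\chi_0P_E\big[[P_E,x_1],[P_E,x_2]\big]\chi_0\big).
\end{equation}
The filling factor is $\nu(E)=\frac{2\pi}B\,\E\tr(\chi_0P_E\chi_0)$. For large $B$ it increases by $1$ across each band. We say that $H$ is \textit{localized} in $I$ if its spectrum in $I$ is pure point and each corresponding eigenfunction satisfies $\|\chi_n\psi\|\le C_\psi e^{-|n|/5}$. Put $B_0=-B$.

\begin{thm}\label{thm1}
Consider Model I and fix $j_0\ge1$. There is $c_\star>0$ such that, for all large $B$, there is $\cG\subset\cO$ with $\mes(\cO\setminus\cG)\le e^{-c_\star B}$ and the following properties. Let $0\le j\le j_0$ and
\[I_j=\big[B_j+e^{-c_\star B},\ B_{j+1}-e^{-c_\star B}\big].\]
\begin{itemize}
\item[(i)] For every $\theta$ and a.e.\ $\Omega\in\cG$, $H$ is localized in $I_j$.
\item[(ii)] For every $\Omega\in\cG$, $\nu$ is continuous on $I_j$ and $\sigma(E)=j$ for all $E\in I_j$.
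\item[(iii)] If $j\ge1$, then uniformly in $\Omega$ as $B\to\infty$,
\[\nu(B_j+e^{-c_\star B})-\nu(B_j-e^{-c_\star B})\le1-\mes\{u>0\}+o(1).\]
\end{itemize}
If $b=1$, then {\rm(ii)} holds for every Diophantine $\Omega$, with $c_\star$ and the threshold for $B$ depending also on the Diophantine constants.
\end{thm}

\begin{thm}\label{thm2}
Consider Model II and fix $j\ge1$. Let $\varepsilon=\frac1{300b}$, $\delta=B^{-1+\varepsilon}$ and
\[I^\pm=\big[B_j+v_\pm-\delta,\ B_j+v_\pm+\delta\big].\]
For all large $B$ there is $\cG\subset\cO$ with $\mes(\cO\setminus\cG)\le B^{-1/10}$ and the following properties.
\begin{itemize}
\item[(i)] For every $\theta$ and a.e.\ $\Omega\in\cG$, $H$ is localized in $I^-\cup I^+$.
\item[(ii)] For every $\Omega\in\cG$, $\nu$ is continuous and nonconstant on each of $I^\pm$. Moreover $\sigma=j-1$ on $I^-$ and $\sigma=j$ on $I^+$.
\end{itemize}
\end{thm}

\begin{rem}
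\begin{itemize}
\item[(1)] By Theorem \ref{thm1}(ii) and (iii), the plateaus occupy at least the fraction $\mes\{u>0\}-o(1)$ of each unit interval of filling factors considered. This fraction is close to $1$ when the dots nearly fill the cells.
\item[(2)] The potential in Theorem \ref{thm1}(ii) can be completely explicit. An example is $\sum_n\cos2\pi(\theta+\sqrt2n_1+\sqrt3n_2)\,u(x-n)$.
\item[(3)] Theorem \ref{thm2} covers the sums of plane waves $\sum_{i=1}^b\cos2\pi(\theta_i+\omega_i\cdot x)$ with $b\ge3$.
\item[(4)] We do not determine the spectral type in the excluded windows of Theorem \ref{thm1}. The intervals in Theorem \ref{thm2} shrink as $B$ grows. One expects localization at all energies where the level lines of $V$ are closed and bounded, but we do not prove this.
\end{itemize}
\end{rem}

Let us describe the proof. A Landau level has no exponentially localized Wannier basis \cite{Tho84}, and Dirichlet squares carry edge states. So we project onto no level and impose no boundary conditions. As in \cite{CH96}, we cut off the potential instead. We write $H=H_0+W_1W_2$ and study the Birman--Schwinger operator
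\[A=1+W_2(H_0-E)^{-1}W_1.\]
This is a non-self-adjoint quasi-periodic matrix on $\Z^2$ with operator entries. We prove a large deviation theorem (LDT) for its Green's functions by multi-scale analysis. The scheme, with its good annuli, Cartan estimate and elimination of the energy, is that of \cite{Bou07,JLS20}. Three points are specific to the present problem.
\begin{itemize}
\item The entries are infinite dimensional, and their Hilbert--Schmidt norms grow with $B$. We count small singular values rather than bad sites, and we start at scales that are large powers of these norms.
\item We apply Cartan's estimate to exponentially weighted operators, using a parametrix modulo Hilbert--Schmidt operators. This controls the norm and the decay together and needs no regions other than squares.
\item Model II has no small hopping parameter. At the initial scale we use positivity to show that a square containing a well of $V$ contributes only $O(B^\varepsilon)$ small singular values.
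\end{itemize}

Section 2 sets up the operator $A$ and the semi-algebraic tools. Section 3 proves the LDT, and Section 4 deduces the theorems. Facts on the Landau resolvent and two operator lemmas are proved in the Appendix.

\section{Preliminaries}

\subsection{Some notation}
For lattice points, $|n|$ is the maximum norm. Let $\Lambda_L=\{n\in\Z^2:|n|\le L\}$. A \textit{square} is a translate of some $\Lambda_L$. Put $\chi_\Lambda=\sum_{n\in\Lambda}\chi_n$. Balls in parameter space are Euclidean, and a dyadic number is a power of $2$.

Constants $C,c>0$ may depend on $v,u,\cO$ and the band index, but not on $B$, except in Section 4 and Lemma \ref{dos}, where any such dependence is stated. Constants in exponents, as in $L^C$ for a scale or a degree $L$, depend only on dimensions. The field $B$ is always large.

For $0\le m\le3$ and $\be\in\{(\pm1,0),(0,\pm1)\}$ let
\[S^{m,\be}=e^{m\be\cdot x}Se^{-m\be\cdot x},\qquad \|S\|_{(m)}=\max_\be\|S^{m,\be}\|.\]
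By the three lines theorem this norm is nondecreasing in $m$. We have
\begin{equation}\label{blocks}
\|\chi_nS\chi_{n'}\|\le Ce^{-m|n-n'|}\|S\|_{(m)},\qquad
\|S\|_{(m)}\le C\sum_{k\in\Z^2}e^{m|k|}\sup_n\|\chi_{n+k}S\chi_n\|.
\end{equation}

\subsection{The Birman--Schwinger operator}
We fix one energy interval $I$, a splitting $H=H_0+W$ with $W=W_1W_2$, and a large number $M$.

In Model I, take $I=I_j$, $H_0=H_B$, $M=e^{2c_\star B}$ and
\[W_1=\sum_n\sqrt u(\cdot-n),\qquad W_2=\sum_nv(\theta+\Omega n)\sqrt u(\cdot-n).\]
In Model II we treat $I=I^-$ and subtract a constant so that $v_-=0$. Take $H_0=H_B+2\delta$, $W_1=1$, $W_2=V-2\delta$ and $M=B^2$. For $I^+$ one normalizes $v_+=0$ and takes $H_0=H_B-2\delta$, $W_2=V+2\delta$. The proof is then the same with $-W_2$ and $-(H_0-E)^{-1}$, whose product is unchanged.

Put $R_0=(H_0-E)^{-1}$, $K=W_2R_0W_1$ and $A=1+K$. In both models $|I|\le M$ and $\dist(I,\spec H_0)\ge M^{-1}$. By Lemma \ref{kernel}, for $E\in I$,
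\begin{equation}\label{hop}
\|\chi_nR_0\chi_{n'}\|_{\HS}+\|\chi_nK\chi_{n'}\|_{\HS}\le Me^{-10|n-n'|}.
\end{equation}
For finite $\Lambda$, let $A_\Lambda$ be the compression of $A$ to the range of $\chi_\Lambda$. It is the identity plus a Hilbert--Schmidt operator.

Let $L\ge M$ and $\Lambda\subset\Lambda_L$. Then $A_\Lambda$ is holomorphic in $(\theta,\Omega,E)$ on the complex $L^{-2}$-neighborhood of $\T^b\times\cO\times I$, and its blocks still obey \eqref{hop}. By Cauchy's estimate, a complex change of a real parameter by at most $\rho\le L^{-3}$ gives
\begin{equation}\label{lip}
\|\Delta A_\Lambda\|_{(m)}\le L^4\rho.
\end{equation}

\subsection{Green's functions}
Let $G_\Lambda=A_\Lambda^{-1}$, with infinite norm if $A_\Lambda$ is not invertible. Put $H_\Lambda=H_0+\chi_\Lambda W$ and $R_\Lambda(z)=(H_\Lambda-z)^{-1}$ on $L^2(\R^2)$. Then
\begin{equation}\label{BS}
\begin{split}
G_\Lambda&=1-\chi_\Lambda W_2R_\Lambda(E)W_1\chi_\Lambda,\\
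R_\Lambda(E)&=R_0-R_0W_1\chi_\Lambda G_\Lambda\chi_\Lambda W_2R_0.
\end{split}
\end{equation}
Write $\Gamma_L^m(\theta)=\Gamma_L^m(\theta,\Omega,E)=\|G_{\Lambda_L}\|_{(m)}$. Magnetic translations commute with $H_B$, so
\[\|G_{n+\Lambda_L}\|_{(m)}=\Gamma_L^m(\theta+\Omega n).\]

\begin{defn}
A frequency $\Omega$ satisfies $\LDE(L,m,t,s)$ if
\[\mes\{\theta\in\T^b:\Gamma_L^m(\theta,\Omega,E)>e^t\}\le e^{-s}\quad\text{for all }E\in I.\]
\end{defn}

We often use the following geometric fact. If $\Lambda$ is a square at least as large as $\Lambda_L$ and $n\in\Lambda$, then some translate of $\Lambda_L$ lies in $\Lambda$ and contains $(n+\Lambda_L)\cap\Lambda$. Its center is within distance $L$ of $n$.

\subsection{Semi-algebraic sets}
A semi-algebraic set has degree at most $D\ge2$ if it is described by sign conditions on $k$ polynomials of degree at most $d$, with $kd\le D$. In fixed dimension, complements and projections have degree at most $D^C$. A subset of $\R$ of degree $D$ has at most $D^C$ components. See \cite{BPR06} and \cite[Chapter 9]{Bou05}.

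It follows that a set $S\subset[0,1]^k$ of degree $D$ that contains no cube of side $\lambda$ satisfies
\begin{equation}\label{thin}
\mes S\le D^C\lambda.
\end{equation}
Indeed, for each coordinate vector $e_i$ in turn, replace $S$ by $\{x:x+[0,\lambda]e_i\subset S\}$. Each replacement loses measure at most $D^C\lambda$, and the last set is empty.

We use two results of Bourgain, which are also stated in \cite[Section 2]{JLS20}.

\begin{lem}[Lemma 1.18, \cite{Bou07}]\label{B1}
Let $S\subset[0,1]^k\times[0,1]^l$ have degree $D$, and suppose $\mes\{x:(x,y)\in S\}<\eta$ for every $y$. Then the set of $(x_1,\dots,x_{2^l})$ for which some $y$ satisfies $(x_i,y)\in S$ for all $i$ has measure at most $D^C\eta^{c}$. Here $C,c>0$ depend only on $k,l$.
\end{lem}

\begin{lem}[Lemma 1.20, \cite{Bou07}]\label{B2}
There is $C=C(k,J)$ with the following property. Let $S\subset[0,1]^{k(J+1)}$ have degree $D$ and measure less than $\eta$. Let $\mathcal N_1,\dots,\mathcal N_J\subset\Z^k$ be finite. Suppose that $\min_i|n_i|>(D|n'|)^C$ whenever $n\in\mathcal N_l$ and $n'\in\mathcal N_{l-1}$, and that $|n|^C<1/\eta$ on $\mathcal N_J$. Write $n\omega=(n_1\omega_1,\dots,n_k\omega_k)$. Then the set of $\omega\in[0,1]^k$ with
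\[(\omega,n^{(1)}\omega,\dots,n^{(J)}\omega)\bmod1\in S\quad\text{for some }n^{(l)}\in\mathcal N_l\]
has measure at most $D^C/\min_{n\in\mathcal N_1}\min_i|n_i|$.
\end{lem}

Call $n\in\Z^2\setminus\{0\}$ of \textit{type one} if $|n_1|,|n_2|\ge|n|/4$, and of \textit{type two} otherwise. For type two, the coordinates $2n_1-n_2$ and $n_2-n_1$ of $n$ in the basis $(1,1),(1,2)$ both have modulus at least $|n|/2$.

\begin{lem}\label{elim}
There is $C=C(b,J)$ with the following property for large $D$. Let $S\subset\cO\times[0,1]^{bJ}$ have degree at most $D$. Let $\rho_l\le\rho_l'$, $1\le l\le J$, satisfy
\[\rho_1\ge D^C,\qquad\rho_{l+1}\ge(\rho_l')^C,\qquad\eta\le(\rho_J')^{-C}.\]
Then there is $\mathcal E\subset\cO$ with $\mes\mathcal E\le D^C/\rho_1$ such that, if $\Omega\notin\mathcal E$ and $\mes S(\Omega)\le\eta$, then
\[(\Omega n^{(1)},\dots,\Omega n^{(J)})\bmod1\notin S(\Omega)\]
whenever the $n^{(l)}$ have the same type and $\rho_l\le|n^{(l)}|\le\rho_l'$. Here $S(\Omega)$ is the section of $S$ over $\Omega$.
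\end{lem}

\begin{proof}
Keep only the part of $S$ over those $\Omega$ for which $S(\Omega)$ contains no cube of side $2\eta^{1/(bJ)}$. This retains all $\Omega$ with $\mes S(\Omega)\le\eta$. By \eqref{thin}, the new set has degree at most $D^C$ and measure at most $D^C\eta^{1/(bJ)}$.

Fix a type, and let $f_1,f_2$ be the corresponding basis of $\Z^2$. Put $\omega=(\Omega f_1,\Omega f_2)\in\R^{2b}$. If $n=\alpha_1f_1+\alpha_2f_2$, then $\Omega n$ is the sum of the two halves of $(\alpha_1,\dots,\alpha_1,\alpha_2,\dots,\alpha_2)\omega$, and $|\alpha_1|,|\alpha_2|$ are comparable to $|n|$. Pull $S$ back under the measure preserving map $(y',y'')\mapsto y'+y''\bmod1$ in each of the $J$ factors. Now apply Lemma \ref{B2} with $k=2b$ on each of the boundedly many integer translates of the unit cube that meet the range of $\omega$.
\end{proof}

\begin{lem}\label{semi}
Let $L\ge M$, $0\le m\le3$ and $10\log L\le t\le L$. There is $X\subset[0,1]^b\times\cO\times I$, semi-algebraic of degree at most $L^C$, with
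\[\{\Gamma_L^m>e^{2t}\}\subset X\subset\{\Gamma_L^m>e^t\}.\]
\end{lem}

\begin{proof}
Divide the parameter set into at most $L^C$ boxes of side at most $L^{-6}$. Fix a box and a direction $\be$. By \eqref{hop}, $A_{\Lambda_L}^{m,\be}$ has at most $CM^2L^2\le L^5$ singular values below $\frac12$. By \eqref{lip}, Lemma \ref{cartan}(i) applies with $\tau=\frac12$ on the complex ball of radius $L^{-5}$ around the center of the box. It gives a matrix $\cM$ of size at most $L^5$. If this size is zero, the Green's function has norm at most $4$ and we take nothing from this box.

Otherwise let $\cM_1$ be the Taylor polynomial of $\cM$ of degree $L$. On the box, $\|\cM-\cM_1\|\le e^{-3L}$. Take the part of the box where
\[\|\operatorname{adj}\cM_1\|_{\HS}^2\ge e^{3t}|\det\cM_1|^2,\]
that is, where $\|\cM_1^{-1}\|_{\HS}\ge e^{3t/2}$. This is a polynomial inequality of degree at most $2L^6$. Let $X$ be the union over the boxes and the four directions. The operator and Hilbert--Schmidt norms differ by a factor at most $L^{5/2}\le e^{t/4}$, so \eqref{grushin} gives both inclusions.
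\end{proof}

\section{LDT for Green's functions}

\begin{thm}[LDT]\label{ldt}
There is $a=a(b)>0$ such that the following holds for large $B$, with $c_\star$ small in Model I. There are $N_0$ and $\cG\subset\cO$ such that every $\Omega\in\cG$ satisfies
\[\LDE(N,1,\sqrt N,N^a)\quad\text{for all dyadic }N\ge N_0.\]
The measure of $\cO\setminus\cG$ is at most $M^{-1}$ in Model I, and at most $CB^{-7/60}$ in Model II.
\end{thm}

The proof has three steps.

\medskip\noindent{\bf STEP 1: The Initial Scale}

\begin{prop}\label{init}
Fix $q\ge5$ and let $L_0=\lceil M\rceil$. For large $B$, and $c_\star$ small in terms of $q$, there are numbers
\begin{equation}\label{ini}
q\log L_0\le s_0\le t_0,\qquad qt_0\le s_1\le t_1\le\sqrt{L_0}
\end{equation}
and a set $\cO_0\subset\cO$ on which $\LDE(L_0,2,t_i,s_i)$ holds for $i=0,1$. In Model I, $\cO_0=\cO$. In Model II, $\mes(\cO\setminus\cO_0)\le CB^{-7/60}$.
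\end{prop}

\begin{proof}[\bf Proof for Model I]
The dots are a positive distance apart. By Lemma \ref{kernel}, there is $c_1=c_1(u)>0$ such that, for small $c_\star$, the off-diagonal part of $K$ has $\|\cdot\|_{(2)}$-norm at most $e^{-2c_1B}$. The diagonal block of $A$ at $n$ is unitarily equivalent to $1+v(\theta+\Omega n)K_0$. Here $K_0=\sqrt uR_0\sqrt u$ is self-adjoint and $\|K_0\|_{\HS}\le CM$.

Suppose the inverse of this block has norm greater than $T\ge2$. Then $K_0$ has an eigenvalue $\lambda$ with
\[|\lambda|\ge(2\|v\|_\infty)^{-1},\qquad|v(\theta+\Omega n)+1/\lambda|\le2\|v\|_\infty/T.\]
There are at most $CM^2$ eigenvalues of this size. By the {\L}ojasiewicz inequality (see \cite{GS01}), there is $\gamma\in(0,1]$ with $\mes\{|v-y|\le\eta\}\le C\eta^\gamma$ for all $y\in\R$ and $\eta>0$. The weights are comparable to constants on each cell. A Neumann series therefore gives
\[\mes\{\Gamma_{L_0}^2>e^t\}\le CL_0^4e^{-\gamma t}\le e^{-\gamma t/2}\quad\text{for }10\gamma^{-1}\log L_0\le t\le c_1B.\]
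Take $s_0=q\log L_0$, $t_0=2s_0/\gamma$, $s_1=qt_0$ and $t_1=2s_1/\gamma$. Then $t_1=4q^2\gamma^{-2}\log L_0\le c_1B$ if $c_\star$ is small.
\end{proof}

\begin{proof}[\bf Proof for Model II]
Let $\ell=\lfloor B^{1/(20b)}\rfloor$. In this proof all operators act on the union of the cells of $\Lambda_\ell$. Fix $\be$, and let $R$ be the compression of $R_0^{3,\be}$. Thus $A_{\Lambda_\ell}^{3,\be}=1+WR$.

\textit{Positivity.} By Lemma \ref{kernel}, $R_0=\zeta^{-1}\Pi+R'$. Here $\Pi$ projects onto the $j$-th level, $\zeta\in[\delta,3\delta]$, and $\|R'\|_{(3)}\le C/B$. The real part of $\Pi^{3,\be}$ has kernel $\cosh(3\be\cdot(x-y))\Pi(x,y)$, so by the Schur test it differs from $\Pi$ by at most $C/B$ in norm. (This gain of one order is in the spirit of the Combes--Thomas estimate of \cite{BCH97}.) Hence, for any function $0\le w\le C$, the operator $F_w=1+\sqrt wR\sqrt w$ satisfies
\begin{equation}\label{pos}
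\operatorname{Re}F_w\ge1-\frac{C}{B\delta}\ge\frac12,\qquad\|F_w^{-1}\|\le2.
\end{equation}
In particular, if $W\ge0$ on the square, then
\begin{equation}\label{nowell}
\|(1+WR)^{-1}\|=\|1-\sqrt WF_W^{-1}\sqrt WR\|\le C/\delta.
\end{equation}

\textit{Separation of the wells.} Let $\cO_0$ be the set of $\Omega$ with
\[\dist(k,\Omega\R^2)>2B^{-1/3}\quad\text{for all }k\in\Z^b,\ 0<|k|\le C_0\ell,\]
where $C_0=C_0(\cO)$ is large. In an orthonormal basis that starts with $k/\|k\|$, this distance is at least a constant times the modulus of the minor of $\Omega$ formed by the second and third rows. So each $k$ excludes measure at most $CB^{-1/6}$. In total, $\mes(\cO\setminus\cO_0)\le C\ell^bB^{-1/6}\le CB^{-7/60}$.

Fix $\Omega\in\cO_0$ and $\theta\in\R^b$. Choose a lift $\theta_*$ of each of the finitely many minimum points of $v$. For each $\theta_*$ there is at most one $k\in\Z^b$ such that $\theta+\Omega x$ comes within $B^{-1/3}$ of $\theta_*+k$ for some $x$ in the square. We call such a point $\theta_*+k$ a \textit{well}. The number of wells is bounded.

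\textit{Counting singular values.} Let $h=\kappa\sqrt\delta$, where $\kappa\ge2$ is a constant to be chosen. Put $V=V_{\theta,\Omega}$, $w=V+h^2$ and $Z=1-F_w^{-1}$, so that $\|Z\|\le3$. For $z\in\C^b$ let $W_z=V_{\theta+z,\Omega}-2\delta$, and define
\[\widehat A(z)=w^{-1/2}(1+W_zR)\,w^{1/2}F_w^{-1}=1-(1-W_z/w)Z.\]
Since $v\ge0$, we have $|\nabla v|\le C\sqrt v$. Hence $|W_z-W_0|\le C(\|z\|/h)w$ for $\|z\|\le h$. So there is $c_0>0$, independent of $\kappa$, such that
\[\|\widehat A(z)-\widehat A(0)\|\le\tfrac18\quad\text{for }\|z\|\le\rho:=c_0h.\]

We have $0\le1-W_0/w\le2h^2/w$. Outside the set $\mathcal C=\{V<24h^2\}$ this is at most $\frac2{25}$, and it contributes at most $\frac14$ to the norm of $\widehat A(0)-1$. The minima are nondegenerate and $\Omega$ has rank two, so $\mathcal C$ lies in one disc of radius $Ch$ for each well. For $x\in\mathcal C$ we have $w(y)\le C(h^2+\|x-y\|^2)$. As $Z=\sqrt wR\sqrt wF_w^{-1}$ and $h^2\ge1/B$, Lemma \ref{kernel} gives
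\[\|\mathbf 1_{\mathcal C}Z\|_{\HS}^2\le C\mes(\mathcal C)\,h^2\,\frac{B}{\delta^2}\,h^2\le C\kappa^6B\delta.\]
Therefore $\widehat A(0)$ has at most $C\kappa^6B^\varepsilon$ singular values below $\frac12$.

\textit{Cartan's estimate.} Let $z$ be real, $\|z\|\le\rho/20$, and suppose $W_z<0$ somewhere on the square. Then $z$ lies within $C\sqrt\delta$ of the plane $\theta_*+k-\theta-\Omega\R^2$ for some well $\theta_*+k$. Since $b\ge3$, such $z$ form at most the fraction $C/(c_0\kappa)$ of the ball. Fix $\kappa$ so that this is less than $1$. Then \eqref{nowell} holds at some $z_0$ in the ball, and $\|\widehat A(z_0)^{-1}\|\le B^3$. Conversely, $\|(1+W_zR)^{-1}\|\le B\|\widehat A(z)^{-1}\|$ for all $z$.

Apply Lemma \ref{cartan}(ii), sum over $\be$, and cover $\T^b$ by balls of bounded total volume. For $t\ge B^{3\varepsilon}$ we get
\[\mes\{\Gamma_\ell^3>e^t\}\le C\exp\Big(-\frac{ct}{B^\varepsilon\log B}\Big)\le\exp(-tB^{-2\varepsilon}).\]
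If also $t\le\sqrt\ell$, then Lemma \ref{paste}(i) gives
\[\mes\{\Gamma_{L_0}^2>e^{2t}\}\le9L_0^2\exp(-tB^{-2\varepsilon})\le\exp(-tB^{-2\varepsilon}/2).\]
Both $t=B^{3\varepsilon}$ and $t=B^{6\varepsilon}$ are admissible. They give $(t_0,s_0)=(2B^{3\varepsilon},B^\varepsilon/2)$ and $(t_1,s_1)=(2B^{6\varepsilon},B^{4\varepsilon}/2)$, which satisfy \eqref{ini}.
\end{proof}

\noindent{\bf STEP 2: Elimination of Frequencies}

Let $J=2^{b+1}$. Choose exponents $a_1<\dots<a_{2J}=10^{-3}$ with $a_{i+1}=100Ca_i$, where $C$ is the constant of Lemma \ref{elim}. Put $a=a_1/2$ and $\mathcal R_N=\{N^{a_i}:1\le i\le2J\}$. Below, $p=p(b)$ is a sufficiently large constant. In particular $pa\ge4$.

\begin{prop}\label{annuli}
Let $1\le m\le3$, $M\le L\le N^{1/p}$ and $p\log N\le s\le t\le\sqrt L$. There is $\mathcal E_N\subset\cO$ with $\mes\mathcal E_N\le N^{-a}$ and the following property. If $\Omega\notin\mathcal E_N$ satisfies $\LDE(L,m,t,s)$, then for every $\theta\in\T^b$ and $E\in I$ there is $r\in\mathcal R_N$ with
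\begin{equation}\label{good}
\Gamma_L^m(\theta+\Omega n,\Omega,E)\le e^{2t}\quad\text{for all }r\le|n|\le r^{100}.
\end{equation}
\end{prop}

\begin{proof}
Take $X$ from Lemma \ref{semi}. Let $S$ be the set of $(\Omega,y_1,\dots,y_J)$ for which some $(\theta,E)$ satisfies
\[((\theta+y_l)\bmod1,\ \Omega,\ E)\in X,\qquad1\le l\le J.\]
Its degree is at most $L^C\le N^{C/p}$. Suppose $\Omega$ satisfies $\LDE(L,m,t,s)$. Rescale $I$ to $[0,1]$ and apply Lemma \ref{B1} to eliminate the $b+1$ variables $(\theta,E)$. This gives $\mes S(\Omega)\le L^CN^{-cp}$ with $c=c(b)$.

For large $p$, Lemma \ref{elim} applies to any $J$ of the $2J$ annuli $r\le|n|\le r^{100}$, $r\in\mathcal R_N$. The union $\mathcal E_N$ of the resulting exceptional sets has measure at most $L^CN^{-2a}\le N^{-a}$.

If \eqref{good} failed for every $r$, each annulus would contain a point $n$ with $(\theta+\Omega n,\Omega,E)\in X$. At least $J$ of these points would have the same type. This is impossible for $\Omega\notin\mathcal E_N$.
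\end{proof}

\noindent{\bf STEP 3: The Induction}

\begin{prop}\label{step}
In the setting of Proposition \ref{annuli}, let $L\le L'\le N^{1/p}$ and $pt\le s'\le t'\le\sqrt{L'}$. If $\Omega\notin\mathcal E_N$ satisfies $\LDE(L,m,t,s)$ and $\LDE(L',m,t',s')$, then it satisfies
\[\LDE(N,\ m-2L^{-1/4},\ \sqrt N,\ N^a).\]
\end{prop}

\begin{proof}
Fix $E$. Put $m'=m-L^{-1/4}$ and $\rho=e^{-4t}$. Cover $\T^b$ by balls of radius $\rho/20$ of bounded total volume. Fix one ball $\mathcal B$, with center $\theta_0$.

For $n\in\Lambda_N$, let $r=r(n)$ be given by Proposition \ref{annuli} at the phase $\theta_0+\Omega n$. Put $\ell_n=\lfloor r^{100}/4\rfloor$. Let $Q_n\subset\Lambda_N$ be a translate of $\Lambda_{\ell_n}$ that contains $(n+\Lambda_{\ell_n})\cap\Lambda_N$. We apply Lemma \ref{cartan} to $A_{Q_n}^{m',\be}(\theta_0+z)$ and check its three hypotheses.

First, let $n'\in Q_n$ with $|n'-n|\ge r+L$. Take a translate of $\Lambda_L$ in $Q_n$ that contains $(n'+\Lambda_L)\cap Q_n$. The distance from its center to $n$ lies between $r$ and $r^{100}$, so \eqref{good} applies to it. At most $25r^2$ sites of $Q_n$ remain. By Lemma \ref{paste}(ii), at $z=0$ there are at most $CM^2r^2\le r^3$ singular values below $\tau=e^{-3t}$.

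Second, \eqref{lip} shows that the operator changes by at most $N^4\rho\le\tau/4$ on the complex ball of radius $\rho$.

Third, consider the phases for which some translate of $\Lambda_{L'}$ in $\Lambda_N$ has $\|G\|_{(m)}>e^{t'}$. They have measure at most $9N^2e^{-pt}<\mes\mathcal B$. So some phase in $\mathcal B$ is not among them. At that phase Lemma \ref{paste}(i) gives $\|G_{Q_n}\|_{(m')}\le e^{2t'}$.

Since $t'\le r$, Lemma \ref{cartan}(ii) now yields
\[\mes\big\{\theta\in\mathcal B:\|G_{Q_n}\|_{(m')}>e^{\sqrt{\ell_n}}\big\}\le C\rho^b\exp(-c\sqrt{\ell_n}/r^4)\le\rho^be^{-r^{40}}.\]
We have $r\ge N^{2a}$. Summing over $n$ and $\mathcal B$, we remove a set of phases of measure at most $e^{-N^a}$. For any other phase, apply Lemma \ref{paste}(i) to $\Lambda_N$ with the squares $Q_n$ and $\ell=L$. As $\ell_n\le N^{1/10}$, we obtain
\[\|G_{\Lambda_N}\|_{(m-2L^{-1/4})}\le L\exp(N^{1/20})\le e^{\sqrt N}.\qedhere\]
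\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{ldt}]
Let $p'=2p^2/a$, and apply Proposition \ref{init} with $q=pp'$. Put $N_0=L_0^p$ and $m_N=1+N^{-a/(10p)}$. We show by induction over dyadic $N\ge N_0$ that $\LDE(N,m_N,\sqrt N,N^a)$ holds on $\cO_0$, outside the sets $\mathcal E_{N'}$ with $N'\le N$.

If $N\le L_0^{p'}$, apply Proposition \ref{step} with $L=L'=L_0$, $m=2$, $(t,s)=(t_0,s_0)$ and $(t',s')=(t_1,s_1)$. Its hypotheses follow from \eqref{ini}.

If $N>L_0^{p'}$, let $L'$ be the largest dyadic number not exceeding $N^{1/p}$, and $L$ the largest not exceeding $(L')^a$. Then $N_0\le N^{a/p}/4\le L\le L'<N$, so the induction hypothesis applies at $L$ and $L'$. Take
\[m=m_{L'},\qquad(t,s)=(\sqrt L,L^a),\qquad(t',s')=(\sqrt{L'},(L')^a).\]
Then $s\ge p\log N$, $s'\ge L\ge pt$ and $m_{L'}-2L^{-1/4}\ge m_N$. So Proposition \ref{step} applies again.

Let $\cG=\cO_0\setminus\bigcup_N\mathcal E_N$. The removed sets have total measure at most $CN_0^{-a}\le M^{-1}$.
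\end{proof}

\begin{rem}\label{dio}
Let $b=1$ and $\dist(\Omega n,\Z)\ge\gamma_0|n|^{-\vartheta}$ for $n\ne0$. Then Proposition \ref{step} holds for $\Omega$ without any exceptional set, provided $p$ is large in terms of $\vartheta$ and $B$ is large. Indeed, the section $X(\Omega,E)$ consists of at most $L^C$ intervals of length at most $N^{-p}$. Each contains $\theta_0+\Omega n$ for at most one $n\in\Lambda_N$. By Lemma \ref{paste}(ii), $A^{m',\be}_{\Lambda_N}(\theta_0)$ has at most $L^C\le N^{1/10}$ singular values below $e^{-3t}$. Apply Lemma \ref{cartan}(ii) as above, with $\Lambda_N$ in place of $Q_n$. It gives $\mes\{\Gamma_N^{m'}>e^{\sqrt N}\}\le C\exp(-cN^{3/10})$. Hence the conclusion of Theorem \ref{ldt} holds for this $\Omega$ in Model I.
\end{rem}

\section{Proofs of Theorems \ref{thm1} and \ref{thm2}}

In Propositions \ref{AL}--\ref{plateau} the field is fixed, and constants may depend on it. We remove from $\cG$ the null set of $\Omega$ for which the action $\theta\mapsto\theta+\Omega n$ is not ergodic. By Lemma \ref{kernel} and the resolvent identity, the operators $\chi_n(H+\bi)^{-1}$ and $\chi_n(H_\Lambda+\bi)^{-1}$ have uniformly bounded Hilbert--Schmidt norms.

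\begin{prop}\label{AL}
For every $\theta$ and a.e.\ $\Omega\in\cG$, $H$ is localized in $I$.
\end{prop}

\begin{proof}
Fix $\theta$. For large dyadic $N$, let $L$ be the largest dyadic number not exceeding $N^{1/p}$. We use Proposition \ref{annuli} with $m=1$, $t=\sqrt L$ and $s=L^a$.

\textit{Elimination of the energy.} Apply Lemma \ref{semi} at each scale $\lceil r\rceil$, $r\in\mathcal R_N$, with $m=0$ and $t=L/8$. Let $X'$ be the union of the resulting sets. Let $X''$ be the set given by Lemma \ref{semi} at scale $L$ with $m=1$ and $t=2\sqrt L$. The set
\[S=\{(\Omega,y):\ (\theta,\Omega,E)\in X'\text{ and }(\theta+y,\Omega,E)\in X''\text{ for some }E\in I\}\]
has degree at most $N^C$.

If $(\theta,\Omega,E)\in X'$, then by \eqref{BS} the energy $E$ is within $Ce^{-L/8}$ of an eigenvalue $E'$ of $H_\Lambda$, for one of the squares $\Lambda=\Lambda_{\lceil r\rceil}$. A normalized eigenfunction $\psi$ for $E'$ satisfies
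\[\|\chi_\Lambda W\psi\|=\|(H_0-E')\psi\|\ge(2M)^{-1}.\]
The Hilbert--Schmidt bound above then shows that there are at most $CN^2$ such eigenvalues. So $E$ is within $Ce^{-L/8}$ of one of $CN^2$ points $E_i\in I$, which depend only on $\theta$ and $\Omega$. If also $\Gamma_L^1(\theta+y,\Omega,E)>e^{2\sqrt L}$, then \eqref{lip} gives $\Gamma_L^1(\theta+y,\Omega,E_i)>e^{\sqrt L}$. Hence $\mes S(\Omega)\le CN^2e^{-L^a}$ for $\Omega\in\cG$.

Apply Lemma \ref{elim} with $J=1$, $\rho_1=N^k$ and $\rho_1'=N^{2k}$, where $k=k(b)$ is large. Its exceptional set has measure at most $1/N$. By the Borel--Cantelli lemma, a.e.\ $\Omega\in\cG$ avoids this set and $\mathcal E_N$ for all large dyadic $N$. Fix such an $\Omega$. For large $N$ and $E\in I$, the inequality $\max_{r\in\mathcal R_N}\Gamma^0_{\lceil r\rceil}(\theta)>e^{L/4}$ then implies
\begin{equation}\label{far}
\Gamma_L^1(\theta+\Omega n)\le e^{4\sqrt L}\quad\text{for }N^k\le|n|\le N^{2k}.
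\end{equation}

\textit{Decay.} The operator $(1+|x|)^{-2}(H+\bi)^{-1}$ is Hilbert--Schmidt. So for spectrally almost every $E$, the equation $H\psi=E\psi$ has a solution $\psi\ne0$ with $\|\chi_n\psi\|\le C(1+|n|)^2$; see \cite{PSW89}. Let $\psi$ be any such solution with $E\in I$. Since $R_0$ decays exponentially, $\psi=-R_0W\psi$. Thus $\varphi=W_2\psi$ is nonzero and $A\varphi=0$. For every square $\Lambda$,
\begin{equation}\label{poisson}
A_\Lambda\chi_\Lambda\varphi=-\chi_\Lambda K(1-\chi_\Lambda)\varphi.
\end{equation}

Let $N$ be large, and let $r$ be as in \eqref{good}. Applying \eqref{poisson} to $n+\Lambda_L$, and using \eqref{blocks} and \eqref{hop}, we get $\|\chi_n\varphi\|\le e^{-L/2}$ for $r\le|n|\le r^{100}$. So for $\Lambda=\Lambda_{\lceil r\rceil}$ the right side of \eqref{poisson} has norm at most $e^{-L/3}$. Since $\|\chi_\Lambda\varphi\|$ is bounded below as $N\to\infty$, we have $\Gamma^0_{\lceil r\rceil}(\theta)>e^{L/4}$. Hence \eqref{far} holds.

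Now let $4N^k\le|n|\le N^{2k}/4$ and $\Lambda=n+\Lambda_{\lfloor|n|/2\rfloor}$. By \eqref{far} and Lemma \ref{paste}(i), $\|G_\Lambda\|_{(1/2)}\le Le^{4\sqrt L}$. Then \eqref{poisson} gives $\|\chi_n\varphi\|\le e^{-|n|/5}$. These ranges cover all large $|n|$. Finally $\psi=-R_0W_1\varphi$ decays at the same rate. So spectrally almost every $E\in I$ is an eigenvalue, and the spectrum in $I$ is pure point.
\end{proof}

Write $\langle S\rangle=(\E\|S\|_{\HS}^2)^{1/2}$. The next proof combines the contour representation of \cite{AG98} with subharmonicity in the energy, as used in \cite{ASFH01}.

\begin{prop}\label{fermi}
If $\Omega$ satisfies the conclusion of Theorem \ref{ldt}, then $\nu$ is continuous on $I$ and
\begin{equation}\label{decay}
\sup_{E\in I}\langle\chi_0P_E\chi_n\rangle\le Ce^{-|n|^{a/2}}.
\end{equation}
\end{prop}

\begin{proof}
Let $N$ be large and dyadic, with $N\le|n|<2N$. Put $\Lambda=\Lambda_N$, $\eta_0=e^{-3\sqrt N}$ and $R(z)=(H-z)^{-1}$. Call $(\theta,E)$ \textit{good} if $\Gamma_N^1\le e^{\sqrt N}$. For a good pair, \eqref{BS} and a Neumann series give $\|R_\Lambda(z)\|_{(1)}\le e^{2\sqrt N}$ for $|z-E|\le\eta_0$. On the domain of $H$,
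\[\chi_0=\chi_0R_\Lambda(z)(H-z)-Y(z),\qquad Y(z)=\chi_0R_\Lambda(z)W(1-\chi_\Lambda),\]
and $\|Y(z)\|\le e^{-2N/3}$. Consequently, for a good pair,
\begin{align}
\|\chi_0f(H)\|&\le e^{2\sqrt N}\sup_\lambda|(\lambda-E)f(\lambda)|+e^{-2N/3}\sup|f|,\label{fH}\\
\|\chi_0R(E\pm\bi\eta_0)\chi_n\|&\le e^{-N/2}.\label{line}
\end{align}
Take $f=\mathbf 1_{\{E\}}$ in \eqref{fH} and let $N\to\infty$. This shows that $d\nu$ has no atom at $E$.

Fix $E\in I$ and $\eta\in[\eta_0,1]$. The function $\log\|\chi_0R(z)\chi_n\|$ is subharmonic and at most $3\sqrt N$ on $\operatorname{Im}z\ge\eta_0$. The harmonic measure of $I+\bi\eta_0$ in this half-plane, seen from $E+\bi\eta$, is at least a constant $c_I>0$. By Fubini's theorem, the energies of $I$ that are not good have expected harmonic measure at most $e^{-N^a}$. So, outside a set of phases of measure $Ce^{-N^a}$, the good energies have harmonic measure at least $c_I/2$. For those phases, \eqref{line} and the Poisson inequality give $\|\chi_0R(E+\bi\eta)\chi_n\|\le e^{-cN}$. For the others we use the bound $1/\eta$. The lower half-plane is the same, so
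\begin{equation}\label{vertical}
\E\|\chi_0R(E\pm\bi\eta)\chi_n\|\le e^{-cN}+C\eta^{-1}e^{-N^a}.
\end{equation}

Consider the rectangle with vertices $E\pm\bi$ and $E_*\pm\bi$, where $E_*$ lies at least $1$ below the spectrum. Remove from its boundary the segment between $E\pm\bi\eta_0$, and call the rest $\mathcal C$. Then
\[P_E=-\frac1{2\pi\bi}\int_{\mathcal C}R(z)\,dz+f(H),\qquad|f|\le1,\quad|(\lambda-E)f(\lambda)|\le\eta_0.\]
On the three sides away from $E$ we use the Combes--Thomas estimate \cite{GK03}. On the remaining side we use \eqref{vertical}, and for $f(H)$ we use \eqref{fH}. This gives
\[\E\|\chi_0P_E\chi_n\|\le C\big(e^{-cN}+\sqrt Ne^{-N^a}+e^{-\sqrt N}\big).\]
Since $\|\chi_0P_E\chi_n\|_{\HS}^2\le\|\chi_0P_E\chi_n\|\,\|\chi_0P_E\|_{\HS}\|P_E\chi_n\|_{\HS}$, \eqref{decay} follows.
\end{proof}

We use the following theorem of Germinet-Klein-Schenker.

\begin{lem}[Theorem 2.1, \cite{GKS09}]\label{GKS}
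For a Landau Hamiltonian with a bounded $\Z^2$-ergodic potential, suppose that $\sum_n|n|\langle\chi_nP_E\chi_0\rangle^\beta<\infty$ for some $\beta\in(0,1)$. Then \eqref{hall} is well defined and is an integer.
\end{lem}

\begin{prop}\label{plateau}
Under the assumption of Proposition \ref{fermi}, and for an ergodic action, $\sigma$ is a constant integer on $I$. In the spectral gap between the bands of $B_j$ and $B_{j+1}$ we have $\sigma=j$, and below the spectrum $\sigma=0$.
\end{prop}

\begin{proof}
By Lemma \ref{GKS}, $\sigma$ is an integer on $I$. Expand \eqref{hall} as a sum over $n,n'\in\Z^2$ of the terms
\[\E\tr\big(\chi_0P_E\chi_n[P_E,x_1]\chi_{n'}[P_E,x_2]\chi_0\big)\]
and the terms with $x_1,x_2$ exchanged. We have
\[\langle\chi_n[P_E,x_i]\chi_{n'}\rangle\le C(1+|n-n'|)\langle\chi_nP_E\chi_{n'}\rangle.\]
By \eqref{decay} and covariance, the sum converges uniformly on $I$. Each term is continuous in $E$, because $\langle\chi_n(P_E-P_{E'})\rangle^2=\frac B{2\pi}|\nu(E)-\nu(E')|$. Hence $\sigma$ is continuous on $I$, and so it is constant.

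In a gap the Fermi projection does not depend on $E$, so take $E=2jB$. This energy stays in a gap of $H_B+\lambda V$ for $0\le\lambda\le1$. By the Combes--Thomas estimate and the resolvent identity, the Fermi projections decay uniformly, and $\chi_nP_E$ is continuous in $\lambda$ in the norm $\langle\cdot\rangle$. The same argument shows that $\sigma$ is independent of $\lambda$. At $\lambda=0$ its value is $j$; see \cite{ASS94,BES94,GKS07}.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{thm1}]
Intersect the sets $\cG$ obtained for $I_0,\dots,I_{j_0}$. The excluded measure is at most $(j_0+1)e^{-2c_\star B}\le e^{-c_\star B}$. Part (i) is Proposition \ref{AL}. Part (ii) follows from Propositions \ref{fermi} and \ref{plateau}, since $2jB\in I_j$. The Diophantine case follows from Remark \ref{dio}.

For (iii) we use Lemma \ref{dos}. The windows shrink to a point, and $v\ne0$ almost everywhere. So the limiting law gives the point $0$ the mass $1-\mes\{u>0\}$.
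\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{thm2}]
Intersect the sets $\cG$ for $I^-$ and $I^+$. The excluded measure is at most $CB^{-7/60}\le B^{-1/10}$. The spectrum lies in $\bigcup_j[B_j+v_-,B_j+v_+]$. So the left end of $I^-$ lies just below the $j$-th band, and the right end of $I^+$ lies just above it. Propositions \ref{AL}--\ref{plateau} give all the assertions except that $\nu$ is nonconstant.

Take $I^-$ with $v_-=0$. The orbit of $\theta$ is dense, so there is $x_0$ with $V(x_0)\le1/B$. Then $0\le V(x)\le C(B^{-1}+\|x-x_0\|^2)$. Let $\psi$ be the normalization of the kernel $\Pi(\cdot,x_0)$ of the $j$-th Landau projection. By Lemma \ref{kernel},
\[\|(H-B_j)\psi\|=\|V\psi\|\le C/B<\delta.\]
Thus for every $\theta$ the spectrum meets the interior of $I^-$. The almost sure spectrum is the support of $d\nu$, so $\nu$ is nonconstant on $I^-$. The case of $I^+$ is the same.
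\end{proof}

\appendix
\section{}

Let $g(r)=(1+\log^+(1/r))e^{-r^2/8}$, and let $\Pi_j$ be the projection onto the $j$-th Landau level.

\begin{lem}\label{kernel}
Let $|z|\le C_0B$ and $r=\|x-y\|$. Then
\[|(H_B-z)^{-1}(x,y)|\le\frac{CB}{\dist(z,\spec H_B)}\,g(\sqrt Br).\]
If also $|z-B_j|\le B$, then $(H_B-z)^{-1}=(B_j-z)^{-1}\Pi_j+R'$, where
\[|\Pi_j(x,y)|\le CBe^{-Br^2/8},\qquad|R'(x,y)|\le Cg(\sqrt Br).\]
\end{lem}

\begin{proof}
Up to a factor of modulus one that is independent of $z$, the kernel is
\[\frac1{4\pi}\Gamma(\alpha)e^{-Br^2/4}U(\alpha,1,Br^2/2),\qquad\alpha=\frac12-\frac z{2B},\]
where $\Gamma$ is Euler's function and $U$ is the confluent hypergeometric function; see \cite{DMP99}. The function $U(\alpha,1,\rho)$ is entire in $\alpha$. Locally uniformly in $\alpha$, it is $O(1+|\log\rho|)$ for $\rho\le1$ and polynomially bounded for $\rho\ge1$. The poles of $\Gamma$ are simple and correspond to the Landau levels. This gives the first bound. The kernel of $\Pi_j$ is $\frac B{2\pi}e^{-Br^2/4}$ times a phase and a Laguerre polynomial in $Br^2/2$. The bound on $R'$ follows from the maximum principle on $|z-B_j|\le B$.
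\end{proof}

The next lemma is the analogue of a known strong field limit for random potentials \cite{MP92}.

\begin{lem}\label{dos}
In Model I, the measure $d\nu(B_j+\cdot)$ on $[-\|V\|_\infty,\|V\|_\infty]$ is a probability measure for large $B$. As $B\to\infty$ it converges weakly, uniformly in $\Omega$, to the law of $v(\theta)u(x)$, with $(\theta,x)$ uniform in $\T^b\times[-\frac12,\frac12]^2$.
\end{lem}

\begin{proof}
Let $\mathcal T(S)=\frac{2\pi}B\E\tr(\chi_0S\chi_0)$. This is a trace on covariant operators. Let $\Pi=\Pi_j$, and let $P$ be the spectral projection of $H$ onto the $j$-th band. Expanding the resolvent on $|z-B_j|=B$ gives, with $C$ independent of $B$,
\[\|P-\Pi\|+\|(H-B_j)P-\Pi V\Pi\|\le C/B.\]
Hence $\mathcal T(P)=\mathcal T(\Pi)=1$, and $\mathcal T((H-B_j)^kP)=\mathcal T((\Pi V\Pi)^k)+O(1/B)$ for each $k\ge1$. Next,
\[\mathcal T\big(|(1-\Pi)V\Pi|^2\big)=\frac\pi B\,\E\iint\chi_0(x)|\Pi(x,y)|^2|V(x)-V(y)|^2\,dx\,dy.\]
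This tends to $0$ uniformly in $\Omega$, by Lemma \ref{kernel}, the separation of the dots, and continuity of translations of $u$ in $L^2$. By the Cauchy--Schwarz inequality, $\mathcal T((\Pi V\Pi)^k)=\mathcal T(\Pi V^k\Pi)+o(1)$. Since $\Pi(x,x)=B/2\pi$, the last trace equals $\E\int\chi_0V^k$. So all moments converge.
\end{proof}

\section{}

The first lemma is a parametrix version of the resolvent expansions in \cite[Section 3]{JLS20}.

\begin{lem}\label{paste}
Let $\ell$ be large, $M\le e^{\sqrt\ell}$, $T\ge1$, $\frac12\le m\le3$ and $m'=m-\ell^{-1/4}$. Let $\Lambda$ be a square and $\Lambda_*\subset\Lambda$. Suppose that for each $n\in\Lambda\setminus\Lambda_*$ there are a square $Q_n$ and a number $\ell_n\ge\ell$ with $n\in Q_n\subset\Lambda$ and
\[\dist(n,\Lambda\setminus Q_n)\ge\ell_n,\qquad\|G_{Q_n}\|_{(m)}\le\min(T,e^{4\sqrt{\ell_n}}).\]
\begin{itemize}
\item[(i)] If $\Lambda_*=\emptyset$, then $\|G_\Lambda\|_{(m')}\le\ell T$.
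\item[(ii)] In general, $A_\Lambda^{m',\be}$ has at most $CM^2|\Lambda_*|$ singular values below $(\ell T)^{-1}$.
\end{itemize}
\end{lem}

\begin{proof}
Put $Z=\chi_{\Lambda_*}+\sum_{n\in\Lambda\setminus\Lambda_*}G_{Q_n}\chi_n$. Then $A_\Lambda Z=1+U+S$, where
\[U=\sum_{n\in\Lambda\setminus\Lambda_*}\chi_{\Lambda\setminus Q_n}KG_{Q_n}\chi_n,\qquad S=\chi_\Lambda K\chi_{\Lambda_*}.\]
The block $\chi_{n+k}U\chi_n$ vanishes unless $|k|\ge\ell_n$. In that case, by \eqref{blocks} and \eqref{hop}, its norm is at most $CMe^{4\sqrt{|k|}-m|k|}$. Hence
\[\|U\|_{(m')}\le CM\sum_{|k|\ge\ell}e^{4\sqrt{|k|}-|k|^{3/4}}\le\frac14.\]
Similarly $\|Z\|_{(m')}\le CT\sqrt\ell\le\ell T/2$, and $\|S^{m',\be}\|_{\HS}^2\le CM^2|\Lambda_*|$.

Up to an operator of norm at most $\frac14$, the operator $S^{m',\be}$ has rank at most $16\|S^{m',\be}\|_{\HS}^2$. So on a subspace of at most this codimension,
\[\|(Z^{m',\be})^*(A_\Lambda^{m',\be})^*f\|\ge\tfrac12\|f\|.\]
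The operator $A_\Lambda^{m',\be}$ is Fredholm of index zero. It therefore has the same singular values as its adjoint, including the multiplicity of $0$. Both assertions follow.
\end{proof}

The second lemma is an operator form of the matrix-valued Cartan estimate of \cite[Chapter 14]{Bou05}.

\begin{lem}\label{cartan}
Let $A(z)$ be a holomorphic family of operators on the ball $\|z\|<\rho$ in $\C^k$, with $A(z)-1$ compact. Let $0<\tau\le\frac12$ and $\mu\ge1$. Suppose that $\|A(z)-A(0)\|\le\tau/4$ on the ball, and that $A(0)$ has at most $\mu$ singular values below $\tau$.
\begin{itemize}
\item[(i)] There is a holomorphic square matrix $\cM(z)$ of size at most $\mu$ with $\|\cM\|\le3$ and
\begin{equation}\label{grushin}
\|\cM^{-1}\|\le1+\|A^{-1}\|,\qquad\|A^{-1}\|\le2\tau^{-1}(1+2\|\cM^{-1}\|).
\end{equation}
\item[(ii)] Let $\mathcal B$ be the real ball $\|z\|\le\rho/20$. If $\|A(z_0)^{-1}\|\le T$ for some $z_0\in\mathcal B$, where $T\ge10/\tau$, then for all $t>0$,
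\[\mes\{z\in\mathcal B:\|A(z)^{-1}\|>e^t\}\le C\rho^k\exp\Big(-\frac{ct}{\mu\log T}\Big).\]
Here $C,c>0$ depend only on $k$.
\end{itemize}
\end{lem}

\begin{proof}
(i) Since the index is zero, $A(0)=U|A(0)|$ with $U$ unitary. Let $P=\mathbf 1_{[0,\tau)}(|A(0)|)$ and $F=\tau UP$. Then $\|(A(z)+F)^{-1}\|\le2/\tau$ on the ball. Put $Y=(A+F)^{-1}F$, so that $Y=YP$ and $\|Y\|\le2$. Let $\cM$ be the restriction of $1-PY$ to the range of $P$. We have $A=(A+F)(1-Y)$, and $A$ is invertible exactly when $\cM$ is. In that case
\[A^{-1}=(1+Y\cM^{-1}P)(A+F)^{-1},\qquad\cM^{-1}=P(1+A^{-1}F)P.\]
This gives \eqref{grushin}. If $P=0$, we interpret $\|\cM^{-1}\|$ as $0$ and $\det\cM$ as $1$.

(ii) Let $f=\det(\cM/3)$. By (i),
\[|f|\le1,\qquad|f(z_0)|\ge T^{-2\mu},\qquad\|A^{-1}\|\le T/|f|.\]
Apply the scalar Cartan estimate \cite[Lecture 11]{Lev96} to $f$ on the complexification of each real line through $z_0$. On that line, the points of $\mathcal B$ with $|f|<Te^{-t}$ have length at most $C\rho\exp(-ct/(\mu\log T))$. Now integrate in polar coordinates around $z_0$.
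\end{proof}

\end{document}
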